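# Subquadratic Gossip in Adversarial Dynamic Networks via Batched Codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the dynamic network model of Kuhn, Lynch and Oshman, an adversary chooses a new connected graph on $n$ nodes in every round. With $O(\log n)$-bit messages, the best known bound for delivering $k$ tokens to all nodes has been about $nk/\log n$ rounds. We give a Las Vegas algorithm that takes $O(nk^{6/7}\log^2 n)$ rounds with high probability, even if the adversary sees each round's messages before choosing the graph. All-to-all gossip and exact counting can therefore be done in $O(n^{13/7}\log^2 n)$ rounds. The algorithm combines the batched codes of Yang and Yeung with a procedure that balances the nodes among the batches.

## 1. Introduction

### The problem

We use the model of [1]. There is a fixed set of at most $n$ nodes with distinct identifiers in $[n^c]$, where $c$ is a constant. The bound $n$ is known to the nodes, except in Corollary 3. In each synchronous round:

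1. Every node chooses one message, without knowing who its neighbours will be.
2. The adversary chooses a connected undirected graph on the nodes.
3. Every node receives the messages of its neighbours.

Local computation is unrestricted, and nodes have private coins. The adversary is *strongly adaptive*: it sees all states, all coins tossed so far, and the messages of the current round.

In *$k$-gossip* there are at most $k\le n$ tokens, each initially known to some node, and every node must learn all of them. The bound $k$ is known. Tokens have $b\ge\log n$ bits and messages have $O(b)$ bits. The main case is $b=\Theta(\log n)$.

### Previous results

The following bounds are for $b=\Theta(\log n)$.

- Kuhn, Lynch and Oshman [1] solve $k$-gossip in $O(nk)$ rounds and count the nodes in $O(n^2)$ rounds.
- Haeupler and Karger [2] use random linear network coding to obtain $O(nk/\log n+n\log n)$ rounds, against an adversary that does not see the current round's coins. To my knowledge this is the best previous upper bound. Network coding takes linear time when messages are polynomially long, but its coefficient vectors do not fit in short messages.
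- Dutta, Pandurangan, Rajaraman, Sun and Viola [3] prove that algorithms which only store and forward tokens need $\Omega(nk/\log n)$ rounds against a strongly adaptive adversary. Haeupler and Kuhn [4] extend this bound.
- Augustine, Avin, Liaee, Pandurangan and Rajaraman [5] study token forwarding against an oblivious adversary and ask whether $n$-gossip is possible in $O(n^{2-\varepsilon})$ rounds. They obtain such bounds for a centralized algorithm and for a restricted class of networks.

The question we settle is stated in the introduction of [3]:

> "for small token and message sizes (e.g., $O(\mathrm{polylog}(n))$ bits), we do not know of any algorithm (network coding, or otherwise) that completes $k$-gossip against a strongly adaptive adversary in $o(nk/\mathrm{polylog}(n))$ rounds."

### New results

All our algorithms are distributed, work against a strongly adaptive adversary, and never give a wrong output. The round bounds hold with high probability, meaning with probability $1-n^{-c'}$ for any fixed $c'$.

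**Theorem 1 (broadcast).** If one node holds a sequence of $k\le n$ tokens, all nodes can learn it in $O(nk^{5/6}\log^2 n)$ rounds.

**Theorem 2 (gossip).** $k$-gossip can be solved in $O(nk^{6/7}\,b\log n)$ rounds. For $b=\Theta(\log n)$ this is $O(nk^{6/7}\log^2 n)$.

**Corollary 3 (counting).** Suppose the number $N$ of nodes is unknown and identifiers lie in $[N^c]$. All nodes can learn all identifiers, and hence $N$. With high probability this takes $O(N^{13/7}\log^2N)$ rounds and uses $O(\log N)$-bit messages.

Appending inputs to identifiers gives the same bound for computing any function of $O(\log N)$-bit inputs. Together with [3], Theorem 2 also separates coding from token forwarding by a polynomial factor at logarithmic message size.

### The idea

A BATS code [6] expands a file into an unlimited supply of small *batches*, using random generator matrices. Relays recode only within a batch, so headers stay short. Decoding depends on the total rank received over all batches, so incomplete batches still count. We keep these features. We drop the sparsity of [6], which serves only to speed up decoding, and we use a Reed–Solomon code inside each batch.

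Let $g$ be the desired speed-up, and take batches of size $k/g^2$. A node that cannot yet decode the file holds only $O(g^2)$ complete batches. If such nodes together hold about $g^3$ different batches, a common schedule makes them send about $g$ different symbols per round. Every connected graph then delivers about $g$ useful symbols per round.

The difficulty is to reach this diverse state, because the adversary prefers to copy a few batches everywhere. We treat this as load balancing, with batches as bins and nodes as load. Lightly loaded batches get priority in transmission. The adversary must then either allow many useful receptions or let many nodes move to lighter batches (Lemma 5). Loads are tracked by sampling nodes after the adversary has acted.

## 2. Two tools

In a *min-flood*, every node sends the smallest value it has seen, for $n$ rounds. By connectivity, all nodes learn the minimum, or learn that no node had a value.

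A *priority round* is specified by a totally ordered set of items, common to all nodes. Each node sends the first item of the set that it knows, and is silent if it knows none.

**Lemma 1.** If $d$ distinct items are sent in a priority round, then there are at least $d-1$ distinct pairs $(v,z)$ such that node $v$ receives item $z$ and did not know it before the round.

*Proof.* Group the nodes by the item they send, with the silent nodes as a last group. By connectivity, at least $d-1$ pairs of groups are joined by an edge. For each such pair choose one edge. Let $z$ be the item of the earlier group and $v$ the endpoint in the later group. Then $v$ did not know $z$, since otherwise it would have sent $z$ or an earlier item. The pair $(v,z)$ determines both groups, so these pairs are distinct. ∎

The second tool is a variant of the selective families used in radio networks [7]. For $O\subseteq A$, say that a set $Z$ *selects* $(O,A)$ if $A\cap Z$ has exactly one element and that element lies in $O$.

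**Lemma 2.** For every finite nonempty set $\mathcal U$ and all integers $K,\tau\ge1$, there are sets $Z_1,\dots,Z_\tau\subseteq\mathcal U$ with the following properties.

1. $|Z_i|\le |\mathcal U|/K+\ln(2\tau)$ for all $i$.
2. Whenever $O\subseteq A\subseteq\mathcal U$ and $|A|\le K$, the number of indices $i$ for which $Z_i$ selects $(O,A)$ is at least
$$\frac{\tau|O|}{8K}-|A|\ln(8|\mathcal U|).$$

*Proof.* Put each element in each $Z_i$ independently with probability $1/(2K)$. Then $\mathbb E\,e^{|Z_i|}\le e^{|\mathcal U|/K}$. By Markov's inequality and a union bound, property 1 fails with probability at most $1/2$.

Fix $(O,A)$ with $|A|=a\ge1$. The number $X$ of selecting indices is a sum of independent indicators, with mean
$$\mu\ge\tau\,\frac{|O|}{2K}\Big(1-\frac1{2K}\Big)^{K}\ge\frac{\tau|O|}{4K}.$$
Since $\mathbb E\,e^{-X}\le e^{-\mu/2}$, we have
$$\Pr\big[X<\mu/2-a\ln(8|\mathcal U|)\big]\le(8|\mathcal U|)^{-a}.$$
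There are at most $(2|\mathcal U|)^a$ pairs with $|A|=a$. So property 2 fails with probability at most $\sum_{a\ge1}4^{-a}=1/3$. ∎

Property 2 holds for all pairs at once, so we may apply it to sets determined by the adversary. For this lemma and for Lemma 3, every node computes the lexicographically first object with the stated properties. No shared randomness is needed.

## 3. The batched code

Sections 3–5 prove Theorem 1. The node that initially holds the tokens is the *source*.

### Parameters

Since $n$ is only an upper bound, we may assume it exceeds any fixed constant. By padding the token sequence and increasing $n$, each by at most a constant factor, we may also assume that $k=g^6$ for an integer $g$ and that $k$ divides $n$.

Let $\Lambda=\lceil2\ln n\rceil$. If $g<\Lambda$, flooding the tokens one at a time takes $nk\le nk^{5/6}\Lambda$ rounds, which suffices. So assume $g\ge\Lambda\ge9$, and set
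$$M=g^4,\qquad s=n/g^4,\qquad \lambda=8gs,\qquad R=64\Lambda n,\qquad B=n^3,\qquad C=2\cdot10^5.$$
These are integers. Moreover $s\ge g^2$ and $\ln(8R)\le\Lambda$.

### Batches and symbols

Let $\mathbb F$ be a field of size $q=2^{O(b)}$ with $q\ge2^b$ and $q>4B^4$. View the tokens as a row vector $f\in\mathbb F^k$, the *file*. Fix distinct $\alpha_1,\dots,\alpha_B\in\mathbb F$.

For $p\in[2B]$, *batch* $p$ is the vector $fG_p\in\mathbb F^M$, where $G_p$ is a fixed $k\times M$ matrix. For $t\in[B]$, the *symbol* $(p,t)$ has the value
$$fG_p\,(1,\alpha_t,\dots,\alpha_t^{M-1})^{\mathsf T}.$$
We call $t$ its *label*. The name and value of a symbol fit in $O(b)$ bits. Any $M$ symbols of a batch determine that batch, and hence all its symbols.

**Lemma 3.** The matrices $G_p$ can be chosen so that any $2k$ symbols, at most $M$ from each batch, determine the file.

*Proof.* Choose the matrices independently and uniformly. Fix such a set of symbols and a nonzero $f$. The batches $fG_p$ are independent and uniform. Any $M$ of the Vandermonde vectors are linearly independent, so the $2k$ symbol values are also independent and uniform. They all vanish with probability $q^{-2k}$.

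A union bound over $f$ and the set of symbols gives failure probability at most $q^k(2B^2)^{2k}q^{-2k}<1$. So for some choice of matrices all these linear maps are injective. ∎

### Storage and progress

A node is *finished* if it is the source or has stored $2k$ symbols. An unfinished node processes received symbols one at a time. It stores each new symbol unless it has already stored $M$ symbols of that batch, and it stops storing as soon as it finishes. By Lemma 3, finished nodes know the file.

A node *holds* batch $p$ if it is finished or has stored $M$ symbols of $p$. It *knows* the symbol $(p,t)$ if it has stored that symbol or holds $p$.

Define a potential $\Phi$ by giving each node other than the source:

- one point for each stored symbol;
- $M$ points for each batch of which it has stored $M$ symbols;
- $M$ points if it is finished.

The potential never decreases, and each node contributes at most $2k+2k+M\le5k$.

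**Lemma 4.** A priority round in which $d$ distinct symbols are sent increases $\Phi$ by at least $\min(d-1,M)$.

*Proof.* Consider the pairs $(v,z)$ of Lemma 1. If in every pair $v$ stores $z$, then $\Phi$ increases by at least $d-1$. Otherwise some node completed a batch or finished during this round, which earns $M$ points. ∎

## 4. The broadcast algorithm

The algorithm runs $\Theta(\log n)$ *epochs* and then a *clean-up*. Each epoch consists of a *balancing stage* followed by an *exchange stage*. Stored symbols are kept from one epoch to the next. Rounds are numbered consecutively through the whole run, which has fewer than $B$ rounds.

### Balancing stage

The *participants* of an epoch are the nodes that are unfinished at its start. Let $u$ be their number. The algorithm does not need to know $u$.

Each participant $v$ has an *assignment* $a(v)$. It is either $0$, meaning unassigned, or a batch in $[B]$ that $v$ holds. All nodes maintain identical integer *loads* $x_p$ for $p\in[B]$. The load $x_p$ is an estimate of the number of nodes assigned to $p$. At the start of the epoch, all assignments and loads are $0$. We also define the constant $x_0=\lambda$.

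Rank the batches in $[B]$ by increasing load, breaking ties by index. Order symbols first by the rank of their batch and then by label. The *top* of a node is the first batch in this ranking that it holds. Its *height* $h(v)$ is the load of its top, or $\lambda$ if it holds no batch.

The stage consists of $65g^5$ *steps*. Each step has four parts, and loads change only in the last.

**Parts 1 and 2** ($R$ rounds each). Round number $t$ is a priority round on $\{(p,t):p\in[B]\}$. The label $t$ has not been used before, so each node that has a top sends a new symbol of its top.

**Part 3** ($R$ rounds). Let $T$ be the set of round numbers of Part 2. Take $Z_1,\dots,Z_R$ from Lemma 2 with $\mathcal U=T$, $K=n/g$ and $\tau=R$. The $i$-th round is a priority round on $\{(p,t):p\in[B],\ t\in Z_i\}$.

**Part 4** ($n$ rounds). Each participant computes
$$\operatorname{gap}(v)=x_{a(v)}-h(v).$$
It is *eligible* if $\operatorname{gap}(v)\ge2s$. Each eligible node sets
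$$m_v=\lceil2s^2/\operatorname{gap}(v)\rceil$$
and tosses a coin that shows heads with probability $1/m_v$. A min-flood announces the node $v^*$ with the smallest identifier among those that got heads, together with its assignment, its top and $m_{v^*}$. Then:

- Every eligible node whose identifier is at most that of $v^*$ changes its assignment to its top. If no coin showed heads, every eligible node does so.
- If $v^*$ exists, all nodes add $m_{v^*}$ to the load of its new assignment. They also subtract $m_{v^*}$ from the load of its old assignment, unless that assignment was $0$. We call this an *update*.

An eligible node has $m_v\le s\le\operatorname{gap}(v)/2$. Hence loads always stay in $[0,\lambda]$. It follows that $\operatorname{gap}(v)\le\lambda\le2s^2$, and therefore
$$\frac{2s^2}{\operatorname{gap}(v)}\le m_v\le\frac{4s^2}{\operatorname{gap}(v)}.\tag{1}$$
There are fewer than $B$ steps, so some batch always has load $0$. Thus finished nodes always have height $0$.

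### Exchange stage

Take $Z_1,\dots,Z_\tau$ from Lemma 2 with $\mathcal U=[B]$, $K=2g^2$ and $\tau=6Cng^5$. The $i$-th round of the stage, with round number $t$, is a priority round on $\{(p,t):p\in Z_i\}$.

### Clean-up

For $2Cng^5$ rounds, every finished node sends the symbol $(B+t,t)$ in round number $t$. A min-flood then checks whether any node is unfinished. If so, the algorithm restarts from scratch.

## 5. Analysis of the broadcast algorithm

### One step

Call a step *ripe* if, just before the coins of Part 4 are tossed,
$$\Psi:=\sum_{v\text{ eligible}}\operatorname{gap}(v)\ \ge\ 4s^2 .$$
The next lemma is deterministic and holds for every sequence of connected graphs.

**Lemma 5.** Suppose that $u\ge n/g$ and that at least $u/4$ participants are unassigned at the start of a step. Then the step is ripe or it increases $\Phi$ by at least $gR$.

*Proof.* Let $D$ be the increase of $\Phi$ in the step, and assume $D<gR$. We show that the step is ripe.

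**(a) At most $g$ batches are sent in Parts 2 and 3.** A node's top changes only if it completes a batch whose symbol it has just received, or if it finishes. In the second case its top becomes that of the source. So during Parts 1 and 2 the set of all tops can only shrink.

Let $P$ be the set of tops at the start of Part 2. If $|P|>g$, then more than $g$ distinct symbols were sent in every round of Part 1. Lemma 4 would give $D\ge gR$. Hence $|P|\le g$.

In Part 3, a node sends either a symbol of its top or a stored symbol with label in $T$. Such a stored symbol was sent earlier in Part 2 or 3. By induction on rounds, all tops and the batches of all sent symbols lie in $P$ throughout Parts 2 and 3.

**(b) We may assume that some node stays high.** Suppose all heights are at most $\lambda/2$ at the end of Part 3. Then every unassigned participant has gap at least $\lambda/2=4gs$. This gives $\Psi\ge ugs\ge ns\ge4s^2$, and we are done. Heights do not increase during Parts 1–3, so we may assume that some node has height greater than $\lambda/2$ throughout these parts.

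**(c) Every round of Part 2 sends symbols across a large total height.** Fix $t\in T$. For each symbol $(p,t)$ sent in round $t$, let $v(p,t)$ be a receiver whose height at the start of that round is largest. Write this height as $x_p+w(p,t)$.

Let $y\in[0,\lambda/2]$. The set of nodes of height at most $y$ contains the source but not every node, so some edge leaves it. The endpoint inside the set sends a symbol $(p,t)$ with $x_p\le y<x_p+w(p,t)$. Therefore the intervals $[x_p,\,x_p+w(p,t))$ cover $[0,\lambda/2]$.

Call $(p,t)$ *long* if $w(p,t)\ge2s$. There are at most $g$ intervals, so those of the other symbols have total length at most $2gs=\lambda/4$. Hence, for every $t\in T$,
$$\sum_{p:\ (p,t)\text{ long}}w(p,t)\ \ge\ \lambda/4.\tag{2}$$

Call a long symbol $(p,t)$ *settled* if $v(p,t)$ has height at most $x_p$ at the end of Part 3. Call a round $t\in T$ *bad* if it has an unsettled long symbol.

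**(d) Fewer than $R/2$ rounds are bad.** Let $S$ be the number of bad rounds. For each bad $t$, choose one unsettled long symbol $(p,t)$ and put $t$ in a set $O_v$, where $v=v(p,t)$. The sets $O_v$ are disjoint and have total size $S$.

Let $A_v$ be the set of labels in $T$ that occur among the symbols stored by $v$ at the end of Part 3. By (a), $|A_v|\le gM\le n/g$. All these symbols were stored during this step, so $\sum_v|A_v|\le D$.

Let $t\in O_v$, with chosen symbol $(p,t)$. Because this symbol is unsettled, $v$ holds neither $p$ nor any earlier batch, up to the end of Part 3. In particular $v$ stored $(p,t)$ in round $t$. This shows that $O_v\subseteq A_v$.

Suppose further that $A_v\cap Z_i=\{t\}$. In the $i$-th round of Part 3, $v$ sends $(p,t)$ or an earlier symbol. It does not hold the batch of the symbol it sends, so that symbol is a stored one. Its label therefore lies in $A_v\cap Z_i$ and equals $t$.

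Let $I_i$ be the number of nodes $v$ for which $Z_i$ selects $(O_v,A_v)$. We have shown that these nodes send symbols with distinct labels. Also
$$I_i\le|Z_i|\le64\Lambda g+\Lambda\le65g^2\le M.$$
Lemmas 4 and 2 now give
$$D\ \ge\ \sum_{i=1}^R(I_i-1)\ \ge\ \frac{RS}{8n/g}-\Lambda\sum_v|A_v|-R\ \ge\ 8\Lambda gS-\Lambda D-R .$$
If $S\ge R/2$, then $2\Lambda D\ge(4\Lambda g-1)R\ge2\Lambda gR$. This contradicts $D<gR$.

**(e) The step is ripe.** By (2) and (d), the sum of $w(p,t)$ over all settled long symbols is at least $R\lambda/8$.

Let $(p,t)$ be such a symbol and let $v=v(p,t)$. At the start of round $t$, node $v$ had height $x_p+w(p,t)>0$, so it is a participant. It holds its assignment or is unassigned, so $x_{a(v)}\ge x_p+w(p,t)$. Its height after Part 3 is at most $x_p$. Hence $\operatorname{gap}(v)\ge w(p,t)\ge2s$, and $v$ is eligible.

For a fixed batch $p$, a node equals $v(p,t)$ for at most $M$ long symbols. Indeed, at the start of each such round it does not hold $p$, and during that round it stores a symbol of $p$ or finishes. By (a), each node therefore accounts for at most $gM$ long symbols. So
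$$\Psi\ \ge\ \frac{R\lambda}{8gM}=64\Lambda s^2\ \ge\ 4s^2. \qquad ∎$$

### The balancing stage

For $p\in[B]$, let $r_p$ be the true number of participants assigned to $p$. Regard $r$ and $x$ as vectors in $\mathbb R^B$, with the Euclidean norm.

**Lemma 6.** Condition on any history before an epoch with $u\ge n/g$. With probability at least $1/2$, the balancing stage ends with at least $3u/4$ participants assigned and with $\|r\|^2\le24\lambda u$.

*Proof.* Let $H$ be the number of updates in the stage.

**Loads track assignments.** In each step, reveal the coins of the eligible nodes in increasing order of identifier, stopping at the first heads. The nodes whose coins are revealed in this way are exactly those that change their assignment. The remaining coins do not affect $r$ or $x$ in this step, and we reveal them afterwards. The adversary cannot influence the result of the min-flood.

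Let $e_p$ be the $p$-th unit vector, and put $e_0=0$. A node $v$ that changes its assignment from $o$ to $p$ contributes
$$\xi=(1-m_vY)(e_p-e_o)$$
to $r-x$, where $Y$ is the indicator that its coin shows heads. Condition on everything revealed before this coin, including the adversary's earlier choices. Then $\mathbb EY=1/m_v$, so
$$\mathbb E\,\xi=0,\qquad \mathbb E\|\xi\|^2\le2(m_v-1)\le 2s^2\,\mathbb EY .$$
Thus $r-x$ is a sum of boundedly many martingale differences. The corresponding indicators $Y$ sum to $H$. At the end of the stage we therefore have
$$\mathbb E\sum_{p\in[B]}x_p=\mathbb E\sum_{p\in[B]}r_p\le u,\qquad \mathbb E\|r-x\|^2\le2s^2\,\mathbb EH.\tag{3}$$

**There are few updates.** We use a quadratic potential, as in local load balancing [8]. Let
$$Q=\sum_{p\in[B]}\big(\lambda x_p-x_p^2/2\big).$$
Initially $Q=0$. An update with amount $m$ and gap $\gamma$ increases $Q$ by $m\gamma-m^2$ if the old assignment was a batch, and by $m\gamma-m^2/2$ if it was $0$. Since $m\le\gamma/2$, the increase is at least $m\gamma/2$, which is at least $s^2$ by (1). Hence $Hs^2\le Q\le\lambda\sum_{p\in[B]}x_p$. By (3),
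$$\mathbb EH\le\lambda u/s^2\le8g^5.\tag{4}$$

**The assignments are spread out.** By (3) and (4), $\mathbb E\|r-x\|^2\le2\lambda u$. Since $0\le x_p\le\lambda$, we also have $\mathbb E\|x\|^2\le\lambda u$. Thus
$$\mathbb E\|r\|^2\le2\,\mathbb E\|x\|^2+2\,\mathbb E\|r-x\|^2\le6\lambda u.$$
By Markov's inequality, $\|r\|^2>24\lambda u$ has probability at most $1/4$.

**Most participants get assigned.** In a ripe step, (1) gives $\sum_{v\text{ eligible}}1/m_v\ge\Psi/(4s^2)\ge1$. An update then occurs with conditional probability at least $1-1/e>1/2$. By (4), the expected number of ripe steps is at most $16g^5$.

At most $5kn/(gR)<g^5$ steps can increase $\Phi$ by $gR$ or more. Assigned nodes never become unassigned. So if at least $u/4$ participants are unassigned at the end, Lemma 5 applies to all $65g^5$ steps, and at least $64g^5$ of them are ripe. By Markov's inequality this has probability at most $1/4$. ∎

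### The exchange stage

**Lemma 7.** Suppose that $u\ge Cn/g$ and that the balancing stage ends as described in Lemma 6. Then at most $u/2$ nodes are unfinished after the exchange stage.

*Proof.* Suppose not. Then at least $u/4$ assigned participants remain unfinished. By Cauchy–Schwarz, the number of distinct batches to which they are assigned is at least
$$\frac{(u/4)^2}{24\lambda u}=\frac{ug^3}{3072\,n}.$$
Choose $S=\lceil ug^3/(3072n)\rceil$ of these nodes with distinct assignments. Note that $S\le M$.

For a chosen node $v$, let $A_v$ be the set of batches it holds at the end of the stage. Since $v$ is unfinished, $|A_v|<2k/M=2g^2$. By Lemma 2, the number of $i$ for which $Z_i$ selects $(\{a(v)\},A_v)$ is at least
$$\frac{\tau}{16g^2}-2g^2\ln(8B)\ \ge\ \frac{\tau}{32g^2}.$$
In each of these rounds $v$ sends a symbol of $a(v)$. The chosen nodes have distinct assignments, so by Lemma 4 the stage increases $\Phi$ by at least
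$$\frac{S\tau}{32g^2}-\tau\ \ge\ \tau\Big(\frac{2ug}{Cn}-1\Big)\ \ge\ \frac{\tau ug}{Cn}=6ku .$$
But only participants can gain points, and each gains at most $5k$. This is a contradiction. ∎

### Proof of Theorem 1

By Lemmas 6 and 7, an epoch that starts with at least $Cn/g$ unfinished nodes halves their number with conditional probability at least $1/2$. By a Chernoff bound, after $\Theta(\log n)$ epochs fewer than $Cn/g$ nodes are unfinished, with high probability.

Each clean-up round uses a batch that has never been sent before. As long as unfinished nodes exist, one of them is adjacent to a finished node and stores the symbol. Hence $2k\cdot Cn/g=2Cng^5$ rounds finish all nodes.

An epoch takes $65g^5(3R+n)+6Cng^5=O(ng^5\log n)$ rounds. A run therefore takes $O(nk^{5/6}\log^2n)$ rounds, which is less than $B$ for large $n$. It succeeds with high probability, and the final check ensures that the algorithm stops only when every node knows the file. ∎

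## 6. From broadcast to gossip

As in [2], we repeatedly gather many tokens at one node and then broadcast them.

**Proof of Theorem 2.** Let $\kappa=\lceil k^{6/7}\rceil$. Call a token *pending* if it has not yet been broadcast.

An *attempt of length $\tau$* uses Lemma 2 with $\mathcal U=\{0,1\}^b$ and $K=\kappa$. In its $i$-th round, every node sends the smallest pending token in $Z_i$ that it knows. This is a priority round. After $\tau$ rounds, a min-flood looks for a node that knows at least $\kappa$ pending tokens. If there is one, the one with the smallest identifier broadcasts $\kappa$ of them by Theorem 1. Otherwise the attempt *fails*.

Start with $\tau=n$ and repeat attempts, doubling $\tau$ after each failure. After a failure with $\tau\ge n\kappa$, min-flood the pending tokens one at a time until none is left.

Suppose an attempt of length $\tau$ fails while $S$ tokens are pending. Let $A_v$ be the set of pending tokens that $v$ knows at its end, so $|A_v|<\kappa$. Partition the pending tokens into sets $O_v$, where $v$ knew the tokens of $O_v$ at the start of the attempt.

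Whenever $Z_i$ selects $(O_v,A_v)$, node $v$ sends a token of $O_v$. In total at most $n\kappa$ node–token pairs are newly learned. With $L=\ln(8\cdot2^b)=O(b)$, Lemmas 1 and 2 give
$$n\kappa\ \ge\ \frac{\tau S}{8\kappa}-Ln\kappa-\tau .$$
Rearranging,
$$S\ \le\ 8\kappa+\frac{8(L+1)n\kappa^2}{\tau}.\tag{5}$$

We now add up the costs.

- There are at most $k/\kappa+1$ attempts of length $n$. Apart from their broadcasts, they take $O(n\kappa)$ rounds.
- After a failure at length $\tau<n\kappa$, (5) shows that there are at most $9+8(L+1)n\kappa/\tau$ attempts of length $2\tau$. Apart from their broadcasts, they take $O(bn\kappa)$ rounds. There are $O(\log n)$ different lengths.
- After the last failure, (5) leaves $O(b\kappa)$ pending tokens. Flooding them takes $O(bn\kappa)$ rounds.
- There are at most $k/\kappa$ broadcasts. With high probability they take $O\big((k/\kappa)\,n\kappa^{5/6}\log^2n\big)=O(nk^{6/7}\log^2n)$ rounds in total.

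Since $b\ge\log n$, the sum is $O(nk^{6/7}b\log n)$. ∎

## 7. Unknown network size

We use doubling together with the committee verification of [1].

**Proof of Corollary 3.** For $n=2,4,8,\dots$, perform the following test.

1. Run Theorem 2 on the identifiers, with size bound $n$ and $k=n$, for exactly the number of rounds in its high-probability bound. Each node lists the identifiers it has learned, keeping at most $n$.
2. Min-flood the identifiers for $n$ rounds, and let $\ell(v)$ be the smallest one seen by $v$. Perform one run of the broadcast algorithm, in which every node that saw no identifier smaller than its own is a source for its list. Tag each symbol with its source's identifier. Node $v$ ignores symbols whose tag is not $\ell(v)$.
3. Node $v$ takes the colour $\ell(v)$ if it has finished and its identifier occurs in the decoded list. Otherwise it takes the colour $\bot$.
4. For $n$ rounds, every node sends its colour and changes it to $\bot$ on hearing a different one.

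If $n$ is too small, a node may have an identifier above $n^c$ or may be unable to carry out an instruction. Such a node stays silent until item 4 and takes the colour $\bot$.

Whatever the value of $n$, every symbol tagged $\ell$ is a correct symbol of the list of node $\ell$. This holds because symbols are only copied or recomputed from correct symbols with the same tag. Hence each colour other than $\bot$ is taken by at most $n$ nodes.

If the colours are not all equal, each nonempty colour class other than $\bot$ loses a node in every round of item 4. So after the test either every node has colour $\bot$ or none does. In the first case the nodes double $n$. In the second case all nodes share one colour, which proves that $N\le n$ and that all identifiers are at most $n^c$. They then run Theorem 2 with this valid bound and output the result.

The output is always correct. The first test with $n\ge N$ succeeds with high probability, and it has $n\le2N$. The costs of the tests grow geometrically, so the total is $O(N^{13/7}\log^2N)$ rounds. ∎

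## 8. What remains open

We do not claim that the exponent $13/7$ is optimal. The only coins in the algorithm are those of Part 4, and removing them would give a deterministic subquadratic algorithm. The objects in Lemmas 2 and 3 are found by exhaustive search, which the model allows; explicit constructions would make the local computation efficient. Finally, our algorithm uses coding. By [3], token forwarding cannot match it against a strongly adaptive adversary, but we do not resolve the question of [5] about distributed token forwarding against an oblivious one.
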